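\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}{\mathbin{\lrcorner}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
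\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\title{On the Effective B-Semiampleness Conjecture\\ for Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Prokhorov and Shokurov conjectured that a bounded multiple of the moduli part in a canonical bundle formula is basepoint free. For fibrations in Calabi--Yau manifolds with arbitrary singular fibres, we prove that a multiple depending only on the dimension of the fibres is generated over the smooth locus by rational sections whose poles are bounded by discrepancies. Over a curve we obtain a basepoint free multiple which is independent of the genus of the curve and of any polarisation of the fibres.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon (X,\Delta)\to Y$ be an lc-trivial fibration of complex projective varieties, with $\Delta$ effective over the generic point of $Y$. The canonical bundle formula reads
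$$K_X+\Delta\sim_\Q f^*(K_Y+B_Y+M_Y),$$
where $B_Y$ is the discriminant and $M_Y$ is the moduli part. In order to obtain an ordinary pair on $Y$, one replaces $M_Y$ by an effective divisor. Inductive arguments also need control of the coefficients of this divisor, and hence sections of a \emph{bounded} multiple of $M_Y$.

Floris and Lazi\'c \cite{FL19} proved that $M_Y$ is semiample on every divisor over an Ambro model, provided the B-Semiampleness Conjecture holds in lower dimensions. That conjecture is now a theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}, with a second proof in \cite{HLS26a}. The denominators of $M_Y$ are bounded as well \cite{OAI26,HLS26b}. What remains is the third part of \cite[Conjecture 7.13]{PS09}.

\paragraph{Effective B-Semiampleness Conjecture.}
{\em There is a positive integer $I$, depending only on $\dim X$ and on the horizontal coefficients of $\Delta$, such that $IM_Y$ is basepoint free whenever $Y$ is an Ambro model of $f$.}

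\bigskip

This is known, for instance, when the fibres are curves \cite{PS09}, and when the general fibre is klt with big boundary \cite[Corollary 7.8]{BFMT25}. In both cases the fibres can be placed in a bounded family. No such boundedness is known for Calabi--Yau manifolds, already in dimension three. By \cite{Flo14} the essential case is that of a curve $Y$. There the Riemann--Roch theorem gives a free multiple of size about $2g(Y)/\deg M_Y$, so the first difficulty is to remove the genus without bounding a polarisation.

\medskip

\noindent{\bf\large The content of the paper.}
A \emph{Calabi--Yau manifold} is a smooth projective variety $F$ of dimension $n\geq3$ with $\omega_F\simeq\OO_F$ and $H^1(F,\OO_F)=H^2(F,\OO_F)=0$. A \emph{Calabi--Yau fibration} is a surjective morphism $f\colon X\to Y$ of smooth projective varieties whose general fibre is a Calabi--Yau manifold, and such that $f^*P$ has simple normal crossings support over the generic point of every prime divisor $P\subseteq Y$. Every fibration in Calabi--Yau manifolds is birational to one of this form, and we may take $Y$ to be an Ambro model.

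Over the generic point of $P$ write $f^*P=\sum m_iE_i$ and $K_{X/Y}\sim\sum a_iE_i$. The canonical bundle formula records the minimum of the numbers $(a_i+1)/m_i$. We also record their maximum, and define the \emph{defect} of $f$ as
$$D_f=\sum_P\delta_P P,\qquad \delta_P=\max_i\frac{a_i+1}{m_i}-\min_i\frac{a_i+1}{m_i}.$$
This is an effective $\Q$-divisor, supported off the open set $Y^\circ\subseteq Y$ over which $f$ is smooth. A Kulikov degeneration has $\delta_P=0$. Blowing up the node of a Lefschetz degeneration gives $\delta_P=(n-1)/2$.

Our main result is the following.

\begin{thmA}\label{thm:main}
For every $n\geq3$ there is a positive integer $I=I(n)$ with the following property. Let $f\colon X\to Y$ be a Calabi--Yau fibration of relative dimension $n$. Then $IM_Y$ is an integral divisor, and for every integer $m\geq1$ the linear system
$$\big|\,mIM_Y+\lfloor ID_f\rfloor\,\big|$$
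has no base points on $Y^\circ$ and separates any two points of $Y^\circ$ with non-isomorphic fibres.
\end{thmA}

Over a curve this gives basepoint freeness of a multiple of $M_Y$ itself, on all of $Y$.

\begin{thmA}\label{thm:curves}
Let $f\colon X\to Y$ be a Calabi--Yau fibration over a curve, with general fibre $F$ of dimension $n$, and let $I=I(n)$. If $\deg M_Y=0$, then $IM_Y\sim0$. Otherwise $mIM_Y$ is basepoint free for every integer $m$ such that
\begin{enumerate}
\item[(i)] $m\geq I\,(\deg M_Y+\deg D_f)^2/\deg M_Y$, or
\item[(ii)] $m\geq 4+\deg D_f/\deg M_Y$, if $h^1(F,T_F)=1$.
\end{enumerate}
\end{thmA}

The proof also yields an Arakelov inequality in which, unlike in the classical ones \cite{JZ02}, the genus does not appear. Here $\deg F^{n-1}$ is the degree of the second step of the Hodge filtration of $R^nf_*\C$, computed on a cover of $Y$ with unipotent local monodromies and divided by the degree of the cover.

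\begin{corA}\label{cor:arakelov}
In the situation of Theorem \ref{thm:curves}, set $h=h^1(F,T_F)$. Then
$$\deg F^{n-1}\leq(h+1)\deg M_Y+h\deg D_f.$$
\end{corA}

These results fall short of the full conjecture. The general fibre has to be smooth and without boundary, Theorem \ref{thm:main} allows poles along $D_f$, and the multiples in Theorem \ref{thm:curves} depend on $\deg M_Y$ and $\deg D_f$. We do not know whether the model $X$ can always be chosen so that $\deg D_f$ is at most a uniform multiple of $\deg M_Y$.

\medskip

\noindent{\bf\large Sketch of the proof.}
Let $S$ be the moduli space of the fibres, of dimension $h$, with Hodge line bundle $\lambda$. The Bogomolov--Tian--Todorov theorem gives the well-known isomorphism $\omega_S\otimes\det F^{n-1}\simeq\lambda^{h+1}$. Thus bounded powers of $\lambda$ are adjoint bundles, and the method of Angehrn and Siu produces sections on $S$. The constants depend only on $n$ thanks to the bound on transcendental Hodge structures in \cite{HLS26b}.

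These sections can have poles at the boundary of $S$, since the period map may ramify there. The core of the paper is the bound for these poles in Section \ref{sec:main}. The logarithmic unobstructedness theorems \cite{KN94,CLM23} require a nowhere vanishing logarithmic volume form, and a general degeneration is not known to have a model carrying one. We use an arbitrary toroidal model over $\C[[t]]$, on which the volume form vanishes to order at most $k$. In Proposition \ref{pro:unobstructed} we show that all Hodge directions become unobstructed after multiplication by $t^k$. Hence every arc tending to the boundary of $S$ lies in a tube of width $|t|^k$, and this bounds the order of the poles by $hk$.

The power series argument in Proposition \ref{pro:unobstructed} follows the proofs of unobstructedness in \cite{Got04,KKP08,IM10}. The difference is that we run it in an ideal of the algebra of polyvector fields.

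\section{Preliminaries}

We work over $\C$, and $\D$ denotes a small disc around the origin.

\subsection{Hodge bundles}\label{subsec:hodge}

Consider a polarised variation of Hodge structure on the complement of a simple normal crossings divisor in a complex manifold, with unipotent local monodromies. By \cite{Sch73} the Hodge bundles $F^p$ extend to subbundles of the canonical extension of the flat bundle, and the Higgs field $\theta$ has logarithmic poles. These \emph{canonical extensions} commute with pullback along maps of such pairs. We denote them by the same symbols.

On a projective manifold, if the smallest nonzero $F^p$ is a line bundle, then it is nef, and its Hodge metric extends to a semipositive singular metric \cite{FF19}. It is big if $\theta$ is generically injective as a map from the tangent bundle to $\Hom(F^p,\gr_F^{p-1})$. This follows from Griffiths' curvature formula and \cite[Theorem 1.2]{Bou02}.

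For a Calabi--Yau manifold $F$, let $T(F)\subseteq H^n(F,\Q)$ be the smallest Hodge substructure whose complexification contains $H^{n,0}(F)$. The following is a special case of \cite[Theorem 1.1(i)]{HLS26b}.

\begin{thm}\label{thm:rank}
There is an integer $r=r(n)$ such that $\dim_\Q T(F)\leq r$ for every Calabi--Yau manifold $F$ of dimension $n$.
\end{thm}

For the rest of the paper we set
\begin{equation}\label{eq:constants}
q=|\GL_r(\Z/3)|,\qquad a_0=r^2+1,\qquad I=a_0q^2.
\end{equation}
Without Theorem \ref{thm:rank}, all our results hold with $r$ replaced by $b_n(F)$.

\subsection{Moduli of Calabi--Yau manifolds}\label{subsec:moduli}

Let $\cM$ be a connected component of the moduli stack of polarised Calabi--Yau manifolds of dimension $n$. It is a separated Deligne--Mumford stack of finite type with quasi-projective coarse space \cite{Vie95}. By the Bogomolov--Tian--Todorov theorem and since $H^2(F,\OO_F)=0$, it is smooth with tangent spaces $H^1(F,T_F)$. Set $h=\dim\cM$, and denote $\lambda=F^n$ and $N=\det F^{n-1}$.

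\begin{lem}\label{lem:level}
There are a subvariation $\T$ of the middle cohomology on $\cM$ which contains $F^{n-1}$, and a connected \'etale Galois cover $\cS\to\cM$ with group $G$, such that:
\begin{enumerate}
\item[(i)] $h+1\leq r$, and $|G|$ divides $q$,
\item[(ii)] the coarse space $S$ of $\cS$ is smooth and quasi-projective, and $\T$ descends to $S$ and has unipotent local monodromies at infinity,
\item[(iii)] $\theta\colon T_S\to\Hom(\lambda,\gr_F^{n-1})$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
At a very general point of $\cM$, the projector onto $T(F)$ remains a Hodge class under all parallel transports. Therefore parallel transport between very general points maps $T(F)$ onto $T(F')$, and these spaces define a subvariation $\T$ of rank at most $r$. On $\cM$ the map in (iii) is the contraction isomorphism
$$H^1(F,T_F)\simeq\Hom\big(H^{n,0}(F),H^{n-1,1}(F)\big).$$
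Hence $\T$ contains $F^{n-1}$, which has rank $h+1$. Let $\T_\Z$ be the integral lattice of $\T$, and let $\cS$ be a connected component of the stack of bases of $\T_\Z/3\T_\Z$. This gives (i).

An automorphism of a point of $\cS$ has finite order and is trivial on $\T_\Z/3\T_\Z$, so it is trivial on $\T$. It then acts trivially on $H^1(F,T_F)$, and thus on the local deformation space. Therefore $S$ is smooth, the map $\cS\to S$ is \'etale, and $\T$ descends. The space $S$ is finite over the coarse space $S/G$ of $\cM$, hence it is quasi-projective. Finally, the local monodromies are quasi-unipotent and trivial modulo $3$, so they are unipotent.
\end{proof}

Fix a smooth projective compactification $\overline S$ of $S$ with simple normal crossings boundary. For tangent vectors $v_1,\dots,v_h$ and a generator $\sigma$ of $\lambda$ set
$$W_\sigma(v_1,\dots,v_h)=\sigma\wedge\theta(v_1)\sigma\wedge\dots\wedge\theta(v_h)\sigma\in N.$$
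By Lemma \ref{lem:level}(iii), for every integer $a$ there is an isomorphism
$$\iota\colon\omega_S\otimes N\otimes\lambda^{a-h-1}\longrightarrow\lambda^a$$
on $S$, characterised by
\begin{equation}\label{eq:iota}
\alpha(v_1,\dots,v_h)=\frac{\iota(\alpha)}{\sigma^{a}}\;W_\sigma(v_1,\dots,v_h)\otimes\sigma^{a-h-1}.
\end{equation}
Define
$$V_a=\iota\Big(H^0\big(\overline S,\,\omega_{\overline S}\otimes N\otimes\lambda^{a-h-1}\big)\Big)\subseteq H^0(S,\lambda^a).$$

We use the following form of the theorem of Angehrn and Siu, see \cite[Theorems 5.8 and 5.9]{Kol97}.

\begin{thm}\label{thm:AS}
Let $A$ be a nef and big divisor on a smooth projective variety $V$ of dimension $h>0$, and let $x_1,x_2\in V$ be distinct points. Assume that
$$A^{\dim Z}\cdot Z>\big(h(h+1)\big)^{\dim Z}$$
for every positive dimensional subvariety $Z$ containing $x_1$ or $x_2$. Then $|K_V+A|$ is free at both points and separates them.
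\end{thm}

\begin{lem}\label{lem:sections}
If $a>(h+1)^2$, then $V_a$ has no base points on $S$ and separates the points of $S$.
\end{lem}

\begin{proof}
We may assume $h>0$. The line bundles $\lambda$ and $N$ are the smallest Hodge bundles of $\T$ and of $\bigwedge^{h+1}\T$, so they are nef on $\overline S$. Let $Z\subseteq\overline S$ be a subvariety which meets $S$. By Lemma \ref{lem:level}(iii) and \S\ref{subsec:hodge}, the pullback of $\lambda$ to a log resolution of $Z$ is big, hence $\lambda^{\dim Z}\cdot Z\geq1$. Since $a-h-1>h(h+1)$, Theorem \ref{thm:AS} applies to $N\otimes\lambda^{a-h-1}$ and to any two points of $S$.
\end{proof}

\section{Canonical bundle formula}\label{sec:cbf}

Let $f\colon X\to Y$ be a Calabi--Yau fibration. Fix a rational section $\sigma_f$ of $\omega_{X/Y}$ which is a generator on the generic fibre. Then $\Delta=-\ddiv\sigma_f$ is vertical and $K_X+\Delta\sim f^*K_Y$, so $f\colon(X,\Delta)\to Y$ is a klt-trivial fibration. Over the generic point of a prime divisor $P\subseteq Y$ write
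$$f^*P=\sum m_iE_i,\qquad\ddiv\sigma_f=\sum a_iE_i.$$
The generic log canonical threshold of $f^*P$ is $\gamma_P=\min_i(a_i+1)/m_i$. With our choice of $\Delta$ we have $B_Y+M_Y=0$, hence
\begin{equation}\label{eq:M}
M_Y=\sum_P(\gamma_P-1)P.
\end{equation}
Another choice of $\sigma_f$ changes $M_Y$ by a principal divisor and does not change $D_f$. Over $Y^\circ$, the divisor $M_Y$ is the divisor of $\sigma_f$ viewed as a rational section of $f_*\omega_{X/Y}$. In the language of \cite{MN15}, the number $\delta_P$ is the oscillation of the weight function of $\sigma_f$ on the dual complex of the fibre.

\begin{dfn}\label{dfn:model}
Let $y$ be a general point of $P$, and let $C\subseteq Y$ be a smooth curve through $y$ which is transversal to $P$. Near the fibre over $y$, the variety $X_C=X\times_YC$ is smooth, and this fibre has simple normal crossings support and multiplicities $m_i$. Let $(C',0)\to(C,y)$ be a morphism of smooth curves whose ramification index $\ell$ at $0$ is divisible by all $m_i$. The normalisation
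$$\pi\colon\cX\to C'$$
of $X_C\times_CC'$, considered over a small neighbourhood of $0$, is a \emph{toroidal model of $f$ at $P$ of index $\ell$}.
\end{dfn}

The morphism $\pi$ is projective and log smooth, and its fibre $\cX_0$ is reduced. We denote by $\Omega^p$ the sheaf of relative logarithmic $p$-forms. It is locally free, and it is the pullback of the corresponding sheaf on $X_C$. The following is due to Steenbrink \cite[\S2]{Ste77}, see also \cite[\S7]{IKN05}.

\begin{thm}\label{thm:steenbrink}
The sheaves $R^j\pi_*\Omega^p$ are locally free, and the spectral sequence $R^j\pi_*\Omega^p\Rightarrow R^{p+j}\pi_*\Omega^\bullet$ degenerates at $E_1$. The monodromy around $0$ is unipotent, and $R^j\pi_*\Omega^p$ is the graded piece $\gr_F^p$ of the canonical extension of the cohomology in degree $p+j$.
\end{thm}

In particular $\lambda=\pi_*\Omega^n$ on $C'$.

\begin{lem}\label{lem:order}
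Let $\pi$ be a toroidal model of $f$ at $P$ of index $\ell$, and set $k=\ell\delta_P\in\Z$. Then:
\begin{enumerate}
\item[(i)] $\sigma_f$ has order $\ell\mult_PM_Y$ at $0$ as a rational section of $\lambda$,
\item[(ii)] if $\sigma$ is a generator of $\lambda$ at $0$, then the zero divisor $E$ of $\sigma$ as a section of $\Omega^n$ satisfies $0\leq E\leq k\cX_0$.
\end{enumerate}
\end{lem}

\begin{proof}
As a relative logarithmic form on $X_C$, the section $\sigma_f$ has order $a_i+1-m_i$ along $E_i$. The map $\cX\to X_C$ has ramification index $\ell/m_i$ over $E_i$. Hence on $\cX$ the order of $\sigma_f$ along a component over $E_i$ is
$$\ell\Big(\frac{a_i+1}{m_i}-1\Big).$$
The minimum of these numbers is $\ell(\gamma_P-1)$, and their maximum exceeds it by $k$. Since $\cX_0$ is reduced, both statements follow from \eqref{eq:M}.
\end{proof}

\section{Poles along a degeneration}\label{sec:main}

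In this section we prove our main technical results, Propositions \ref{pro:unobstructed} and \ref{pro:tube}, and deduce Theorem \ref{thm:main}.

Fix an ample line bundle $L$ on $X$. It defines a morphism from $Y^\circ$ to a component $\cM$ as in \S\ref{subsec:moduli}. Let $\pi$, $k$, $\sigma$ and $E$ be as in Lemma \ref{lem:order}, and let $t$ be a local parameter at $0\in C'$. Set $R=\C[[t]]$ and $K=\C((t))$, and let $\cX_R$ and $\cX_K$ be the base changes of $\cX$. We write $u=(u_1,\dots,u_h)$, and $\fm$ is the ideal generated by the $u_i$.

\begin{pro}\label{pro:unobstructed}
There is a flat projective deformation $\cZ\to\Spec R[[u]]$ of $\cX_R$ such that:
\begin{enumerate}
\item[(i)] the pullback of $L$ extends to an ample line bundle on $\cZ$,
\item[(ii)] $\cZ$ is smooth over the locus $t\neq0$,
\item[(iii)] if $\xi_i\in H^1(\cX_K,T_{\cX_K})$ is the Kodaira--Spencer class of $\partial/\partial u_i$, then the classes $\xi_i\ip\sigma$ form an $R$-basis of $t^kH^1(\cX_R,\Omega^{n-1})$.
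\end{enumerate}
\end{pro}

\begin{proof}
\emph{Step 1.}
We work on $\cX_R$. Let $\Theta$ be the dual of $\Omega^1$; its sections are $R$-linear derivations. By Lemma \ref{lem:order}(ii), the invertible sheaf $\mathfrak a=\OO(E-k\cX_0)$ is an ideal. Set $\cP^j=\mathfrak a\cdot\bigwedge^j\Theta$. Contraction with $\sigma$ maps $\bigwedge^j\Theta$ isomorphically onto $\Omega^{n-j}(-E)$, hence it gives isomorphisms
\begin{equation}\label{eq:ideal}
\cP^j\simeq t^k\,\Omega^{n-j}.
\end{equation}

On $\cX_K$ the form $\sigma$ vanishes nowhere. There the de Rham differential corresponds, under contraction and up to sign, to an operator $\partial$ of degree $-1$ on polyvector fields. This is a Batalin--Vilkovisky operator. By the Tian--Todorov lemma, the Schouten bracket $[x,x']$ equals
$$\partial(x\wedge x')-\partial x\wedge x'-(-1)^{|x|}x\wedge\partial x'$$
up to sign.

The sheaf $\cP=\bigoplus_j\cP^j$ is stable under $\partial$ by \eqref{eq:ideal}, because the relative differential is $R$-linear. It is stable under the wedge product because $\mathfrak a$ is an ideal. Therefore it is also stable under the bracket. In particular, $\cP^1$ is a sheaf of Lie algebras of $R$-linear derivations.

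\medskip

\emph{Step 2.}
Fix a finite affine cover of $\cX_R$. Let $(A^{j,\bullet},\bar\partial)$ be the Thom--Whitney complex of $\cP^j$ for this cover, see \cite{IM10,FMM12}. It computes the cohomology of $\cP^j$, and
$$A=\bigoplus_{j,l}A^{j,l}$$
inherits the product, the bracket and the operator $\partial$. Thus $A$ is a differential Batalin--Vilkovisky algebra without unit. We give $A^{j,l}$ the degree $l-j$ and set $\mathsf D=\bar\partial+\partial$.

By \eqref{eq:ideal}, the complex $(A,\mathsf D)$ computes the hypercohomology of $t^k\Omega^\bullet\simeq\Omega^\bullet$, shifted by $n$. The subcomplex
$$A'=A^{0,\bullet}\oplus A^{1,\bullet}$$
is stable under the bracket and corresponds to $\Omega^{\geq n-1}$. Theorem \ref{thm:steenbrink} therefore shows that
\begin{equation}\label{eq:degeneration}
H^*(A',\mathsf D)\to H^*(A,\mathsf D)\ \text{ is injective,}\qquad H^0(A',\mathsf D)\to H^1(\cX_R,\cP^1)\ \text{ is surjective,}
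\end{equation}
and that $H^1(\cX_R,\cP^1)$ is a free $R$-module of rank $h$.

\medskip

\emph{Step 3.}
Let $\beta$ be a power series in $u$ without constant term and with coefficients in $A^{0,0}\oplus A^{1,1}$. Then $Q(\beta)=\mathsf D\beta+\frac12[\beta,\beta]$ has coefficients in $A^{0,1}\oplus A^{1,2}$. With the usual sign convention for $\partial$ we have the Batalin--Vilkovisky identity
\begin{equation}\label{eq:BV}
\mathsf D(e^\beta-1)=Q(\beta)\,e^\beta .
\end{equation}
Note that the coefficients of $e^\beta-1$ lie in $A$, since $A$ is stable under products.

We construct $\beta$ with $Q(\beta)=0$ by induction. By \eqref{eq:degeneration} there are $\mathsf D$-closed elements $\beta_1,\dots,\beta_h\in A^{0,0}\oplus A^{1,1}$ whose components in $A^{1,1}$ represent an $R$-basis of $H^1(\cX_R,\cP^1)$. The series $\beta=\sum u_i\beta_i$ satisfies $Q(\beta)\equiv0$ modulo $\fm^2$.

Assume that $Q(\beta)\equiv0$ modulo $\fm^p$ for some $p\geq2$. By \eqref{eq:BV} we have
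$$Q(\beta)\equiv\mathsf D(e^\beta-1)\pmod{\fm^{p+1}}.$$
Thus the part of $Q(\beta)$ of degree $p$ in $u$ has coefficients in $A'$ which are exact in $A$. By \eqref{eq:degeneration} this part equals $\mathsf D\eta$, where $\eta$ is homogeneous of degree $p$ in $u$ with coefficients in $A^{0,0}\oplus A^{1,1}$. Then $Q(\beta-\eta)\equiv0$ modulo $\fm^{p+1}$, and the induction continues.

The component $\mu$ of the resulting series in $A^{1,1}$ satisfies the Maurer--Cartan equation
$$\bar\partial\mu+\tfrac12[\mu,\mu]=0.$$

\medskip

\emph{Step 4.}
By \cite{FMM12}, gauge classes of Maurer--Cartan elements of the Thom--Whitney algebra of a sheaf of Lie algebras correspond, functorially in the Artin ring, to classes of \v Cech $1$-cocycles with values in its exponential group. Hence $\mu$ gives cocycles with values in $\exp(\cP^1\otimes\fm/\fm^p)$ for all $p$. Gluing trivial deformations by them, we obtain a compatible system of locally trivial deformations of $\cX_R$ over the rings $R[u]/\fm^p$. Property (iii) holds by \eqref{eq:ideal} and by the choice of the $\beta_i$.

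By Theorem \ref{thm:steenbrink} the module $H^2(\cX_R,\OO)$ is free of rank $h^2(F,\OO_F)=0$. Therefore the pullback of $L$, which is ample, lifts to all orders. Grothendieck's existence theorem now gives $\cZ$ and (i). As $R[[u]]$-algebras, the completed local rings of $\cZ$ at closed points are those of the trivial deformation of $\cX_R$. Since $\cX_K$ is smooth, this implies (ii).
\end{proof}

\begin{pro}\label{pro:tube}
Assume that the classifying map of $\pi$ lifts to a morphism $C'\setminus\{0\}\to\cS$, and let $c\colon C'\setminus\{0\}\to S$ be the induced map. Then there is a holomorphic map
$$g\colon\D^*\times\D^h\to S$$
which extends to a meromorphic map $\D\times\D^h\dashrightarrow\overline S$, such that $g(t,0)=c(t)$ and such that the vectors $v_i=\frac{\partial g}{\partial u_i}(t,0)$ satisfy
\begin{equation}\label{eq:wronskian}
\ord_0W_\sigma(v_1,\dots,v_h)=hk,
\end{equation}
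where the order is taken in the canonical extension of $N$.
\end{pro}

\begin{proof}
\emph{Step 1.}
Set $U=\Spec\C[[t,u]][1/t]$. The family in Proposition \ref{pro:unobstructed} is smooth and polarised over the connected scheme $U$, so it defines a morphism $U\to\cM$. By Abhyankar's lemma, each connected finite \'etale cover of $U$ is obtained by extracting a root of $t$. Hence the given lift to $\cS$ along $u=0$ extends over $U$. We obtain a morphism $\widehat g\colon U\to S$ which restricts to $c$.

For $\widehat v_i=\frac{\partial\widehat g}{\partial u_i}(t,0)$ we have $\theta(\widehat v_i)\sigma=\pm\,\xi_i\ip\sigma$. By Proposition \ref{pro:unobstructed}(iii) and Theorem \ref{thm:steenbrink}, these classes form a basis of $t^k\gr_F^{n-1}$ over $R$. Thus \eqref{eq:wronskian} holds for the $\widehat v_i$.

\medskip

\emph{Step 2.}
Embed $\overline S$ into a projective space. Let $\Phi_j$ be homogeneous equations of $\overline S$, and let $\Psi_j$ be homogeneous polynomials of positive degree whose common zero set is $\overline S\setminus S$. Since $\C[[t,u]]$ is factorial, the morphism $\widehat g$ is given by a vector $z(t,u)$ of formal power series. After dividing by a unit of $\C[[t]]$, we may assume that $z_0(t)=z(t,0)$ converges. Write
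$$z=z_0(t)+\sum_iu_iw_i(t,u).$$
The fact that $z$ defines a morphism from $U$ to $S$ means that
$$\Phi_j(z)=0\ \text{ for all }j\qquad\text{and}\qquad\sum_j\rho_j\Psi_j(z)=t^b$$
for some power series $\rho_j$ and some integer $b\geq0$.

These are equations with convergent coefficients in the unknowns $w_i$ and $\rho_j$. By Artin's approximation theorem \cite{Art68} they have a convergent solution which agrees with the formal one to any prescribed order. Such a solution defines a map $g$ as in the statement, with $g(t,0)=c(t)$. The vectors $v_i$ depend linearly on $w_i(t,0)$, so they are as close to the $\widehat v_i$ as we wish in the $t$-adic topology. Hence \eqref{eq:wronskian} holds for a sufficiently good approximation.
\end{proof}

\begin{cor}\label{cor:poles}
In the situation of Proposition \ref{pro:tube}, for every $a$ and every $s\in V_a$ we have
$$\ord_0\big(c^*s/\sigma^a\big)\geq-hk.$$
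\end{cor}

\begin{proof}
Write $s=\iota(\alpha)$, where $\alpha$ is a holomorphic $h$-form on $\overline S$ with values in $N\otimes\lambda^{a-h-1}$. The variation $g^*\T$ has unipotent monodromy around $t=0$. Let $\mathcal N$ be the canonical extension of $g^*(N\otimes\lambda^{a-h-1})$ to $\D\times\D^h$. Outside an analytic subset of codimension two, the map $g$ is a morphism to $\overline S$, and there $\mathcal N$ is the pullback of $N\otimes\lambda^{a-h-1}$. By Hartogs' theorem,
$$g^*\alpha\Big(\frac{\partial}{\partial u_1},\dots,\frac{\partial}{\partial u_h}\Big)$$
is a holomorphic section of $\mathcal N$ on the whole polydisc. Restricting to $u=0$, we see that $\alpha(v_1,\dots,v_h)$ has no pole at $t=0$. The claim now follows from \eqref{eq:iota} and \eqref{eq:wronskian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $I$ be as in \eqref{eq:constants}.

\medskip

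\emph{Step 1.}
Let $P\subseteq Y$ be a prime divisor, and let $C$ be as in Definition \ref{dfn:model}. After a base change of $C$ with ramification index $q$, the local monodromy of $\T$ is unipotent, and $\sigma_f$ has integral order in the canonical extension of $\lambda$. This extension commutes with further base change. By Lemma \ref{lem:order}(i) we get $q\mult_PM_Y\in\Z$. Thus $IM_Y$ is integral.

\medskip

\emph{Step 2.}
Set $a=ma_0$, so that $a>(h+1)^2$. For $s\in V_a$ define
$$\widetilde s=\Big(\prod_{\tau\in G}\tau^*s\Big)^{q^2/|G|}\in H^0(S,\lambda^{mI})^G=H^0(\cM,\lambda^{mI}).$$
Its pullback to $Y^\circ$ is $\varphi_s\cdot\sigma_f^{mI}$ for a rational function $\varphi_s$ on $Y$. We claim that, if $\varphi_s\neq0$, then
\begin{equation}\label{eq:effective}
\ddiv\varphi_s+mIM_Y+q^2hD_f\geq0.
\end{equation}

Take a toroidal model at $P$ of index $\ell$ whose classifying map lifts to $\cS$. We choose the point $y\in P$ so general that $\ord_0\varphi_s=\ell\ord_P\varphi_s$. Applying Corollary \ref{cor:poles} to each of the lifts $\tau\circ c$, we find that $c^*\widetilde s$ has order at least $-q^2h\ell\delta_P$ in $\lambda^{mI}$. By Lemma \ref{lem:order}(i) this order equals
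$$\ell\big(\ord_P\varphi_s+mI\mult_PM_Y\big),$$
which proves \eqref{eq:effective}. Since $q^2h\leq I$, the function $\varphi_s$ is a section of $mIM_Y+\lfloor ID_f\rfloor$. On $Y^\circ$ this section vanishes exactly where the pullback of $\widetilde s$ does.

\medskip

\emph{Step 3.}
The points of the coarse space $S/G$ of $\cM$ are the $G$-orbits in $S$. By Lemma \ref{lem:sections}, a general $s\in V_a$ vanishes at no point of a given orbit $O$, and then neither does $\widetilde s$. Now let $x\in S\setminus O$. By the same lemma, a general element $s\in V_a$ among those vanishing at $x$ vanishes at no point of $O$. Then $\widetilde s$ vanishes on the orbit of $x$ and not on $O$.

Therefore the sections $\widetilde s$ have no common zeroes on $S/G$ and separate its points. Points of $Y^\circ$ with non-isomorphic fibres have distinct images in $S/G$, so the theorem follows.
\end{proof}

\section{Fibrations over curves}

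In this section $Y$ is a curve. Fix a finite cover $\rho\colon Y_1\to Y$ by a smooth projective curve such that $\rho^{-1}(Y^\circ)\to\cM$ lifts to $\cS$, and such that every ramification index over a point of $Y\setminus Y^\circ$ is divisible by all multiplicities of the fibre over that point. Each $y\in Y_1$ then gives a toroidal model, and we let $k_y$ be the integer from Lemma \ref{lem:order}. By that lemma, on $Y_1$ we have
\begin{equation}\label{eq:cover}
\ddiv_\lambda(\sigma_f)=\rho^*M_Y\qquad\text{and}\qquad\sum_yk_y\,y=\rho^*D_f,
\end{equation}
where $\ddiv_\lambda(\sigma_f)$ is the divisor of $\sigma_f$ as a rational section of $\lambda$.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
We use the sections $\widetilde s$ from the proof of Theorem \ref{thm:main}, for $s\in V_{a_0}$. Fix one with $\varphi_s\neq0$, and set
$$M'=\ddiv\varphi_s+IM_Y\sim IM_Y.$$
By \eqref{eq:cover}, the divisor of $\widetilde s$ as a rational section of $\lambda^I$ on $Y_1$ is $\rho^*M'$.

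By \S\ref{subsec:hodge} and Lemma \ref{lem:level}(iii), we have $\deg M_Y=0$ if and only if the map $Y_1\to\overline S$ is constant. In that case $\rho^*M'=0$, hence $IM_Y\sim0$. From now on we assume $\deg M_Y>0$.

\medskip

\emph{Step 1.}
Let $Z$ and $Z_1$ be the smooth projective models of the images of $Y^\circ$ in $S/G$ and of $\rho^{-1}(Y^\circ)$ in $S$, respectively. Let $\nu\colon Y\to Z$ be the induced morphism, and set $e=\deg\nu$. Then $Z=Z_1/G_1$, where $G_1\subseteq G$ is the stabiliser of the image curve in $S$.

The divisor of $\widetilde s$ on $Z_1$ is $G_1$-invariant. It is divisible by $q$, since $\widetilde s$ is a $q$-th power. All ramification indices of $Z_1\to Z$ divide $q$, so this divisor is the pullback of an integral divisor $M_Z$ on $Z$. Comparing the pullbacks to $Y_1$ gives
$$M'=\nu^*M_Z,\qquad\deg M_Z=\frac{I\deg M_Y}{e}.$$
Consequently, $mIM_Y$ is basepoint free as soon as
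\begin{equation}\label{eq:RR}
m\deg M_Z\geq2g(Z).
\end{equation}

\medskip

\emph{Step 2.}
The sections $\widetilde s$ define an injective morphism from $S/G$ to a projective space. It maps $Z$ birationally onto a curve of some degree $d$. By \eqref{eq:effective} we have $de\leq I(\deg M_Y+\deg D_f)$. A general projection to the plane then gives
$$2g(Z)\leq(d-1)(d-2)\leq\frac{I^2(\deg M_Y+\deg D_f)^2}{e^2}.$$
Thus \eqref{eq:RR} holds for $m$ as in (i).

\medskip

\emph{Step 3.}
Assume that $h=1$, so that $Z_1=\overline S$, and set $\kappa=\deg D_f/\deg M_Y$. For $a\gg0$ the line bundle $\omega_{\overline S}\otimes N\otimes\lambda^{a-2}$ is globally generated. Hence Corollary \ref{cor:poles} shows that the pullback of $\iota$ to $Y_1$ has a pole of order at most $k_y$ at each point $y$. Since $N$ is nef, taking degrees and using \eqref{eq:cover} we obtain
$$2g(\overline S)-2\leq(2+\kappa)\deg_{\overline S}\lambda.$$
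By the Hurwitz formula for $\overline S\to Z$, this implies $2g(Z)-2\leq(2+\kappa)\deg M_Z$. As $\deg M_Z\geq1$, the inequality \eqref{eq:RR} holds for $m\geq4+\kappa$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:arakelov}]
Let $\mathcal E=\bigoplus_p\gr_F^p$ be the logarithmic Higgs bundle of $\T$ on $Y_1$. Let $\mathcal T\subseteq\End(\mathcal E)$ be the subbundle which agrees over $\rho^{-1}(Y^\circ)$ with the image of the pullback of $T_S$ under $\theta$.

We first argue as in \cite{Zuo00}. Since $\theta\wedge\theta=0$ on $S$, the Higgs field of $\End(\mathcal E)$ vanishes on $\mathcal T$. The Higgs bundle $\End(\mathcal E)$ is semistable of degree zero \cite{Sim90}, hence $\deg\mathcal T\leq0$.

The natural map $\mathcal T\to\Hom(\lambda,\gr_F^{n-1})$ is an isomorphism over $\rho^{-1}(Y^\circ)$. Let $y$ be any other point of $Y_1$, and let $g$ and $v_i$ be as in Proposition \ref{pro:tube}. The Higgs field of $g^*\T$ has only a logarithmic pole along $t=0$, so the endomorphisms $\theta(v_i)$ are holomorphic sections of $\mathcal T$ near $y$. By \eqref{eq:wronskian}, the determinant of our map vanishes at $y$ to order at most $hk_y$. Therefore on $Y_1$ we have
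$$\deg F^{n-1}-(h+1)\deg\lambda=\deg\Hom(\lambda,\gr_F^{n-1})\leq\deg\mathcal T+h\sum_yk_y\leq h\sum_yk_y.$$
We conclude by \eqref{eq:cover}, after dividing by $\deg\rho$.
\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[Art68]{Art68} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968).

\bibitem[BFMT25]{BFMT25} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).

\bibitem[CLM23]{CLM23} K. Chan, N. C. Leung and Z. N. Ma, \emph{Geometry of the Maurer--Cartan equation near degenerate Calabi--Yau varieties}, J. Differential Geom. \textbf{125} (2023).

\bibitem[FMM12]{FMM12} D. Fiorenza, M. Manetti and E. Martinengo, \emph{Cosimplicial DGLAs in deformation theory}, Comm. Algebra \textbf{40} (2012).

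\bibitem[Flo14]{Flo14} E. Floris, \emph{Inductive approach to effective b-semiampleness}, Int. Math. Res. Not. (2014).

\bibitem[FL19]{FL19} E. Floris and V. Lazi\'c, \emph{On the B-Semiampleness Conjecture}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019), Article 12.

\bibitem[FF19]{FF19} O. Fujino and T. Fujisawa, \emph{On semipositivity theorems}, Math. Res. Lett. \textbf{26} (2019).

\bibitem[Got04]{Got04} R. Goto, \emph{Moduli spaces of topological calibrations, Calabi--Yau, hyperK\"ahler, $G_2$ and $\mathrm{Spin}(7)$ structures}, Internat. J. Math. \textbf{15} (2004).

\bibitem[HLS26a]{HLS26a} Z. Hu, K. Liu and Y. Shen, \emph{Semiampleness of Hodge line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.

\bibitem[HLS26b]{HLS26b} Z. Hu, K. Liu and Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem[IM10]{IM10} D. Iacono and M. Manetti, \emph{An algebraic proof of Bogomolov--Tian--Todorov theorem}, in: Deformation Spaces, Vieweg+Teubner, 2010.

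\bibitem[IKN05]{IKN05} L. Illusie, K. Kato and C. Nakayama, \emph{Quasi-unipotent logarithmic Riemann--Hilbert correspondences}, J. Math. Sci. Univ. Tokyo \textbf{12} (2005).

\bibitem[JZ02]{JZ02} J. Jost and K. Zuo, \emph{Arakelov type inequalities for Hodge bundles over algebraic varieties, I}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[KKP08]{KKP08} L. Katzarkov, M. Kontsevich and T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. \textbf{78} (2008).

\bibitem[KN94]{KN94} Y. Kawamata and Y. Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. \textbf{118} (1994).

\bibitem[Kol97]{Kol97} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997).

\bibitem[MN15]{MN15} M. Musta\c{t}\u{a} and J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015).

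\bibitem[OAI26]{OAI26} OpenAI, \emph{Uniform log Iitaka fibrations and bounded moduli denominators}, preprint, 2026, github.com/openai/math.

\bibitem[PS09]{PS09} Yu. Prokhorov and V. Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem[Sim90]{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Ste77]{Ste77} J. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[Vie95]{Vie95} E. Viehweg, \emph{Quasi-projective Moduli for Polarized Manifolds}, Springer, 1995.

\bibitem[Zuo00]{Zuo00} K. Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000).

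\end{thebibliography}

\end{document}
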